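# Lattice points in almost all ellipsoids: Götze's exponent up to a rapidly vanishing loss

Claude

*Autonomous unpublished manuscript*

**Abstract.** Götze conjectured that for almost every lattice in $\mathbb R^n$ the lattice point remainder for the ball of radius $R$ is $O(R^{(n-1)/2+\varepsilon})$. For $n\ge4$ the best known exponent has been $n/2$, from a 1960 theorem of Schmidt. We prove the bound $O(R^{(n-1)/2+\theta_n+\varepsilon})$ with $\theta_n\le\exp(-cn^{1/3}\log n)$. We also prove $\theta_n\le 1/(2n+2)$ and $\theta_2\le1/10$, which improves the almost sure exponent in every dimension $n\geq2$.

## 1. Introduction

For a lattice $\Lambda\subset\mathbb R^n$ put
$$\Delta(R,\Lambda)=\#(\Lambda\cap B_R)-\operatorname{vol}(B_R)/\operatorname{covol}(\Lambda).$$
This is the remainder in the lattice point problem for an ellipsoid, and in Weyl's law for a flat torus. Landau [La] proved $\Delta=\Omega(R^{(n-1)/2})$ for every lattice. Götze [Gö] conjectured that $\Delta\ll R^{(n-1)/2+\varepsilon}$ for almost every lattice; see also [Ke].

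**Previous results.** Schmidt [Sc] bounded the almost sure remainder for any nested family of sets by the square root of the volume, up to logarithms. For balls this gives the exponent $n/2$, which Jarník [Ja] had found for almost all diagonal forms. Kim and Skenderi [KS] extended Schmidt's theorem to tuples of lattice points, with the same saving. Kelmer [Ke] proved Götze's exponent in mean square for each fixed radius, and hence along any fixed lacunary sequence of radii.

To my knowledge, the best almost sure exponents valid for all radii were those in the middle column below. The first two hold for all lattices.

| dimension | previous exponent | this paper |
|---|---|---|
| $2$ | $131/208=0.629\ldots$ (Huxley [Hu]) | $3/5$ |
| $3$ | $231/158=1.462\ldots$ (Guo [Gu]) | $9/8$ |
| $n\ge4$ | $\frac{n-1}2+\frac12$ (Schmidt [Sc]) | $\frac{n-1}2+\frac1{2n+2}$ |
| $n$ large | $\frac{n-1}2+\frac12$ | $\frac{n-1}2+\exp(-cn^{1/3}\log n)$ |

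For the particular lattice $\mathbb Z^2$ the exponent was recently lowered to $293/470=0.623\ldots$ [CGZZ, Wa]. For $\mathbb Z^3$, Heath-Brown's exponent $21/16$ was recently improved in [BK].

Let $\theta_n$ be the infimum of all $\theta\ge0$ such that, for every compact set $\Omega$ of lattices,
$$\int_\Omega\ \sup_{R\le r\le2R}|\Delta(r,\Lambda)|\,d\Lambda\ll_\Omega R^{(n-1)/2+\theta}\qquad(R\ge1).$$

**Theorem 1.**

(a) $\theta_n\le1/(2n+2)$ for all $n\ge2$.

(b) $\theta_2\le1/10$.

(c) There is an absolute constant $c>0$ such that $\theta_n\le\exp(-cn^{1/3}\log n)$ for all $n\geq2$.

Moreover, for almost every $\Lambda$ and every $\varepsilon>0$,
$$\Delta(R,\Lambda)\ll_{\Lambda,\varepsilon}R^{(n-1)/2+\theta_n+\varepsilon}\qquad\text{for all }R\ge1.$$

The last assertion follows from the definition of $\theta_n$ by Markov's inequality and Borel–Cantelli over dyadic $R$. It is invariant under scaling, so it also holds for almost every unimodular lattice. For balls of volume $M$, it improves the relative discrepancy $M^{-1/2+\varepsilon}$ of [KS] for the number of all $\ell$-tuples to $M^{-1/2-(1-2\theta_n)/(2n)+\varepsilon}$, for every $\ell$.

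We do not prove Götze's conjecture itself. For large $n$, the proof gives the conjectured bound for all Fourier frequencies except those of size at most $R^{\exp(-cn^{1/3}\log n)}$, which we estimate trivially.

**Method.** Frequencies of size $K$ contribute $R^{(n-1)/2}K^{-(n+1)/2}$ times an exponential sum with about $K^n$ terms. Passing from a $p$-th moment to a supremum over radii costs $(RK)^{1/p}$. So if $RK=K^\tau$, we need nearly square-root cancellation in a moment of order about $2\tau$.

Decoupling gives moments up to order $2n+2$ (§4). For higher moments we first reduce to frequencies in general position (§6). We then show that few tuples of frequencies have a phase with a large stationary set (§§5, 7, 8).

## 2. Notation and quoted results

We write $e(x)=e^{2\pi ix}$. We parametrize a lattice by the positive definite form $Q$ of its dual, and write $|v|_Q=Q(v)^{1/2}$. Thus $\Delta(r,Q)$ is the remainder in counting $m\in\mathbb Z^n$ with $|m|_{Q^*}\le r$, where $Q^*$ is the dual form.

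The symbol $\Omega$ now denotes a compact set of positive definite forms, and $\|\cdot\|_p$ is the $L^p(\Omega)$ norm. The set $\Omega$ may be enlarged from the left side of an inequality to the right. Implied constants may depend on $n,\varepsilon,\Omega$.

**(A) Decoupling.** For $x\in\mathbb R^{n-1}$ let $\Phi(x)$ be the vector of monomials of degrees 1 and 2. Let $\gamma$ run over cubes of side $\delta$ tiling a bounded set. Suppose $\widehat{F_\gamma}$ is supported within $O(\delta^2)$ of $\Phi(C\gamma)$, where $C\gamma$ is a fixed dilate of $\gamma$. Then for $2\le p\le2n+2$,
$$\Big\|\sum F_\gamma\Big\|_{L^p}\ll\delta^{-(n-1)(\frac12-\frac1p)-\varepsilon}\Big(\sum\|F_\gamma\|_{L^p}^p\Big)^{1/p}.$$

This is the quadratic case of the theorem of Guo and Zhang [GZ]; see [GZK, Theorem 1.1, Example 1.3]. For $n=2$ it is due to Bourgain and Demeter [BD]. With $s=n-1$, the condition there is $j+(s-j-j(j+2))/p\le s/2$ for $(s+1)/2\le j\le s$. At $p=2s+4$ it reads $(s-j)(s+1-j)\ge0$, and it persists for smaller $p$.

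The usual discrete consequence is as follows. If $\mathcal X\subset[0,1]^{n-1}$ is $\gg1/H$-separated, then
$$\operatorname*{avg}_{|z|\le CH^2}\Big|\sum_{x\in\mathcal X}e(z\cdot\Phi(x))\Big|^p\ll H^{p(n-1)/2+\varepsilon}\qquad(2\le p\le2n+2).\tag{2.1}$$

**(B) Moments of lattice point counts.** For a Borel set $A\subset\mathbb R^n\setminus\{0\}$ and an integer $1\le p\le n-1$, the mean of $\#(\Lambda\cap A)^p$ over unimodular lattices is $O(1+\operatorname{vol}(A)^p)$. This follows from Rogers's formula; see [KS, Proposition 2.2].

**(C) Interpolation** [AH]. Let $h\ge5$, $d\ge4$ and $k(h+1)\le\binom{h+d}d$. Then polynomials of degree at most $d$ in $h$ variables take arbitrary prescribed values and gradients at $k$ generic points.

**(D) Semialgebraic sets** [BCR]. We call a set or function *tame* if it is semialgebraic of complexity $O(1)$, with arbitrary real coefficients. We use the following standard facts.

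- First-order definitions preserve tameness.
- A tame set has $O(1)$ components and a null boundary.
- A tame surjection has a tame section.
- A tame function of one variable is $C^1$ and monotone on $O(1)$ intervals that cover its domain up to $O(1)$ points.

## 3. Reduction to exponential sums

A *sum of length $K\ge1/2$* is a function
$$S(t,Q)=\sum_{v\in\mathbb Z^n}a_v\,e(t|v|_Q),\qquad|a_v|\le1,$$
whose coefficients are independent of $t,Q$ and are supported where $K/4\le v_1\le2K$ and $|v_j|\le2v_1$ for all $j$. It is *smooth* if $a_v=W(v/K)$ for a fixed real smooth function $W$. It is *primitive* if $a_v$ is supported on primitive vectors. Given $R\ge4$, put
$$\lambda=RK,\qquad S^*(Q)=\sup_{R/2\le t\le3R}|S(t,Q)|,\qquad y=\frac{v_1}K,\qquad\xi=\frac{(v_2,\dots,v_n)}{v_1}.$$

Convolve the indicator of $B_r$ with a nonnegative radial bump of mass one and radius $\eta=R^{-(n-1)/2}$. The resulting count lies between the sharp counts for the radii $r\pm\eta$, so the smoothing costs $O(R^{(n-1)/2})$.

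Now apply Poisson summation. Frequencies of size $\gg R^{n/2-2/5}$ contribute $O(1)$. At a frequency of length $u\gg1$, the Fourier transform of the ball is
$$r^{(n-1)/2}u^{-(n+1)/2}\sum_\pm e(\pm ru)\,b_\pm(ru),\qquad b_\pm^{(j)}(x)\ll_jx^{-j}.$$
Take a smooth dyadic partition of unity in $v$. After a signed permutation of coordinates, each piece has the support described above.

On the piece of size $K$, the amplitude is $R^{(n-1)/2}K^{-(n+1)/2}A(|v|_Q/K)$, with $A$ in a bounded subset of $C_c^\infty$. Writing $A(u)=\int\widehat A(s)e(su)\,ds$ merely shifts the radius by $\pm s/K$, and the range $|s|>R/4$ is negligible. Hence
$$\sup_{R\le r\le2R}|\Delta(r,Q)|\ll R^{(n-1)/2}\Big(1+\sum K^{-(n+1)/2}S^*(Q)\Big).\tag{3.1}$$
Here the sum contains $O(1)$ smooth sums $S$ for each dyadic length $1\le K\le R^{n/2-2/5}$.

As a function of $t$, a sum of length $K$ has frequencies $O(K)$. Convolution with a reproducing kernel and Hölder's inequality give
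$$S^*(Q)^p\ll1+K\int_{R/4}^{4R}|S(t,Q)|^p\,dt.$$
Since $S(t,Q)=S(R,(t/R)^2Q)$, it follows that
$$\|S^*\|_p\ll1+\lambda^{1/p}\|S\|_p,\tag{3.2}$$
where from now on $S$ means $S(R,\cdot)$.

Finally, sorting $v$ by the greatest common divisor $g$ of its coordinates gives
$$S(t,Q)=\sum_{g\le2K}S_g(gt,Q).\tag{3.3}$$
Here $S_g$ is primitive of length $K/g$. Its radius parameter is $gR$, so its value of $\lambda$ is unchanged.

## 4. Moments up to order $2n+2$

**Proposition 2.** Let $S$ be a sum of length $K$.

(i) If $S$ is smooth and $1\le K\le R^{n/2}$, then $\|S\|_{2n+2}\ll\lambda^\varepsilon K^{\frac{n+1}2-\frac1{2n+2}}$.

(ii) Under the same assumptions, if $n\ge3$, then $\|S\|_{n-1}\ll\lambda^\varepsilon K^{n/2}$.

(iii) If $n=2$ and $S$ is primitive, then $\|S\|_6\ll\lambda^\varepsilon(K+K^{5/3}\lambda^{-1/6})$.

*Proof.* We may assume that $\varepsilon$ is small and $\lambda$ is large. Let $L\asymp\lambda^\varepsilon$ be a power of two. In this proof $\lesssim$ hides a factor $L^{O(1)}$ whose exponent depends only on $n$. "Negligible" means $O_A(\lambda^{-A})$ for every $A$. After splitting $S$ smoothly into $O(L^2)$ pieces, we may assume $|y-y_0|\le L^{-2}$ for a fixed $y_0$.

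Put $\sigma_0=\lambda^{-1/2}$. Insert a smooth partition of unity $\chi(\xi/\sigma_0-\nu)$, $\nu\in\mathbb Z^{n-1}$, with $\chi$ compactly supported, to write $S=\sum_\nu S_\nu$. For a half-open dyadic cube $\gamma\subset\mathbb R^{n-1}$ let $S_\gamma=\sum_{\sigma_0\nu\in\gamma}S_\nu$.

*Step 1: decoupling.* We claim that for dyadic $\sigma\in[\sigma_0,1]$ and $2\le p\le2n+2$,
$$\|S\|_p\lesssim1+\sigma^{-(n-1)/2}\Big(\sigma^{n-1}\sum_{\gamma\text{ of side }\sigma}\|S_\gamma\|_p^p\Big)^{1/p}.\tag{4.1}$$
We use the iteration of [PS] and [BHS].

Let $\gamma$ have corner $\xi^0$ and side $s$, where $L^3\sigma_0\le s\le L^{-2}$, and put $x=(\xi-\xi^0)/s$. Write
$$Q(1,\xi^0+\zeta)=(\alpha+\beta\cdot\zeta)^2+q(\zeta),\qquad\alpha>0.$$
Then $(\alpha,\beta,q)$ are smooth coordinates on the positive definite forms, uniformly in $\xi^0$, and
$$R|v|_Q=\lambda y\Big(\alpha+s\,\beta\cdot x+\frac{s^2q(x)}{2\alpha}\Big)+O(\lambda s^3).$$
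All derivatives of the remainder in $(\beta,q)$ are also $O(\lambda s^3)$.

Fix $\alpha$, so that the main term is affine in $(\beta,q)$. Multiply by a fixed smooth cutoff equal to $1$ on $\Omega$. We have $\lambda s^3\le\lambda s^2L^{-2}$ and $\lambda s^2L^{-2}\ge L^4$. By integration by parts, up to a negligible error, the term indexed by $v$ has Fourier transform supported within $O(\lambda s^2L^{-2})$ of
$$\Big(\lambda sy\,x,\ \frac{\lambda s^2y}{2\alpha}(x_ix_j)_{i\le j}\Big).$$
Divide the two groups of coordinates by $\lambda sy_0$ and $\lambda s^2y_0/(2\alpha)$. The support is then within $O(L^{-2})$ of $\Phi(x)$.

Apply (A) with $\delta=1/L$ and integrate in $\alpha$. This decouples $S_\gamma$ into subcubes of side $s/L$, with constant $O(L^{(n-1)(1/2-1/p)+\varepsilon})$. Start at side $L^{-2}$ and iterate while the side is at least $L^3\sigma$. There are $O(1/\varepsilon)$ steps. The remaining scales at both ends cost $L^{O(1)}$ by the triangle inequality. This proves (4.1).

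*Step 2: a bound from the dual lattice.* Let $N_\gamma$ be the number of vectors occurring in $S_\gamma$. The map
$$v\mapsto\nabla_Q|v|_Q=\frac{v\otimes v}{2|v|_Q}$$
is uniformly bi-Lipschitz on our region. Also, all $Q$-derivatives of $|v|_Q-|v'|_Q$ are $O(|v-v'|)$. So the integral of $e(R(|v|_Q-|v'|_Q))$ against a smooth cutoff is $O_A((1+|v-v'|)^{-A})$. Hence $\|S_\gamma\|_2^2\ll N_\gamma$, and
$$\|S_\gamma\|_p^p\ll N_\gamma^{p-1}.\tag{4.2}$$

*Step 3: a bound from the original lattice.* Suppose $S$ is smooth. Let $G(\xi)$ be the gradient of $|\cdot|_Q$ at $(1,\xi)$. This is a bi-Lipschitz map into the unit sphere of $Q^*$.

Apply Poisson summation to $S_\nu$. Put $\omega=(1,\sigma_0\nu)$ and $G_\nu=G(\sigma_0\nu)$, and substitute $v=K(y\omega+\sigma_0(0,u))$. Then $R|v|_Q-RG_\nu\cdot v$ has bounded derivatives in $(y,u)$.

The term indexed by $m=RG_\nu+z\in\mathbb Z^n$ is therefore $O(K^n\sigma_0^{n-1})$. The terms outside the range
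$$|z\cdot\omega|\le L^3/K,\qquad|z|\ll L^3R\sigma_0$$
have negligible sum. Inside this range,
$$Q^*(m)=R^2+2R\,z\cdot\omega/|\omega|_Q+Q^*(z)=R^2+O(L^6R/K).$$
Each $m$ is in this range for $\lesssim1$ values of $\nu$. So if $\gamma$ has side $\sigma$ and corner $\xi^0$, then up to a negligible error
$$|S_\gamma(Q)|\lesssim K^{(n+1)/2}R^{-(n-1)/2}M_\gamma(Q),\tag{4.3}$$
where $M_\gamma(Q)$ counts $m\in\mathbb Z^n$ with
$$\big||m|_{Q^*}-R\big|\lesssim1/K,\qquad|m-RG(\xi^0)|\lesssim R\sigma.$$

*Proof of (i).* Let $p=2n+2$. If $K\le R$, take $\sigma\asymp1/K\ge\sigma_0$. Then $N_\gamma\ll K$, and (4.1) and (4.2) give the result.

If $K>R$, take $\sigma\asymp1/R\ge\sigma_0$. Then $M_\gamma\lesssim1$, and for each $Q$ a given $m$ is counted by $\lesssim1$ cubes. A given $m$ with $|m|\asymp R$ lies in the shell for a set of $Q$ of measure $\lesssim1/\lambda$. Hence
$$\sigma^{n-1}\sum_\gamma\|M_\gamma\|_p^p\lesssim R^{1-n}R^n/\lambda=1/K.$$
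Now use (4.1) and (4.3).

*Proof of (ii).* Let $p=n-1$ and $V=R^{n-1}/K\ge1$. Since $K^nV=\lambda^{n-1}$, we may take $\sigma^{1-n}\asymp\min(K^n,V)$ in (4.1).

Suppose first that $K^n\le V$. Cover the region $0<|x|\ll K$ by $O(\sigma^{1-n})$ sectors $A$ of angle $O(\sigma)$, each of volume $O(1)$. For $g$ in a fixed compact subset of $\mathrm{SL}_n(\mathbb R)$ of positive measure,
$$\sum_\gamma N_\gamma^p\ll\sum_A\#(\mathbb Z^ng\cap A)^p.$$
Integrating in $g$ and using (B) gives $\sum_\gamma N_\gamma^p\ll\sigma^{1-n}$. Thus $\|S\|_p\lesssim K^{n/2}$.

Now suppose $V<K^n$. Write $|m|_{Q^*}=u|mg|$, where $u\asymp1$ and $g$ lies in a compact subset of $\mathrm{SL}_n(\mathbb R)$. For fixed $u$, cover the shell $|u|x|-R|\lesssim1/K$ by $O(\sigma^{1-n})$ pieces $A$ of angle $O(\sigma)$. Each has volume $\lesssim(R\sigma)^{n-1}/K\asymp1$.

We have $\sum_\gamma M_\gamma^p\lesssim\sum_A\#(\mathbb Z^ng\cap A)^p$, so (B) gives $\sum_\gamma\|M_\gamma\|_p^p\lesssim\sigma^{1-n}$. Therefore
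$$\|S\|_p\lesssim K^{(n+1)/2}(R\sigma)^{-(n-1)/2}\asymp K^{n/2}.$$

*Proof of (iii).* Distinct primitive vectors have slopes $\gg K^{-2}$ apart. Take $\sigma\asymp\max(K^{-2},\sigma_0)$, so that $N_\gamma\ll K^2\sigma$. Then (4.1) and (4.2) give $\|S\|_6\lesssim K^{5/3}\sigma^{1/3}$. ∎

**Proof of Theorem 1(a) and (b).** By (i) and (3.2), each term $K^{-(n+1)/2}S^*$ of (3.1) has $L^{2n+2}$ norm $O(R^{1/(2n+2)+\varepsilon})$. This proves (a).

For $n=2$, combining (iii), (3.2) and (3.3) gives
$$K^{-3/2}\|S^*\|_6\ll R^\varepsilon\big(R^{1/6}K^{-1/3}+K^{1/6}\big).$$
This is $O(R^{1/10+\varepsilon})$ for $R^{1/5}\le K\le R^{3/5}$. For $K<R^{1/5}$ use the trivial bound $K^{-3/2}S^*\ll K^{1/2}$. This proves (b). ∎

## 5. Few phases have large stationary sets

In this section constants may depend on dimensions, degrees and complexities. Let $\mathcal N(E,\rho)$ be the least number of cubes of side $\rho$ that cover $E$. Let $\pi_J$ be the projection to the coordinates in $J$. We set $\operatorname{vol}(\pi_\emptyset E)=1$ for nonempty $E$.

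The next two lemmas go back to Vitushkin and Yomdin; see [YC].

**Lemma 3.** Let $E$ be a nonempty tame subset of a bounded cube in $\mathbb R^\ell$, and let $0<\rho\le1$. Then
$$\mathcal N(E,\rho)\asymp\sum_{J\subset\{1,\dots,\ell\}}\rho^{-|J|}\operatorname{vol}(\pi_JE).\tag{5.1}$$
Consequently:

(a) $\mathcal N(E,\rho^\kappa)\ll\mathcal N(E,\rho)^\kappa$ for $0\le\kappa\le1$.

(b) There are $J$ and $X_0\in E$ such that
$$\operatorname{vol}E\ll\rho^{\ell-|J|},\qquad \operatorname{vol}\pi_J\big(E\cap(X_0+[-\rho,\rho]^\ell)\big)\gg\rho^{|J|}.$$

(c) If $\operatorname{vol}E\gg1$, then $E$ contains a cube of side $\gg1$.

*Proof.* The lower bound in (5.1) is clear. For the upper bound, take a random translate of the grid of mesh $\rho$. In each closed grid cube meeting $E$, choose a face of least dimension that meets $E$. Its relative interior contains a whole component of the intersection of $E$ with its affine hull. Each such component is charged by $O(1)$ cubes, and each grid flat contains $O(1)$ components. The expected number of grid flats that have the coordinates in $J$ fixed and meet $E$ is $\rho^{-|J|}\operatorname{vol}(\pi_JE)$. This proves (5.1).

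Part (a) follows because $\operatorname{vol}(\pi_JE)\ll\operatorname{vol}(\pi_JE)^\kappa$.

For (b), take the largest term in (5.1). Then $\mathcal N(E,\rho)\ll\rho^{-|J|}$, and one cube of an optimal cover carries projected volume $\gg\rho^{|J|}$.

For (c), apply (5.1) to $\partial E$. It meets $O(\rho^{1-\ell})$ grid cubes. Now take $\rho$ to be a small constant. ∎

**Lemma 4.** If $P$ is a polynomial of bounded degree, its values on $E=\{Z\in[-1,1]^\ell:|\nabla P(Z)|\le C\}$ lie in $O(1)$ unit intervals.

*Proof.* The set $P(E)$ has $O(1)$ components. Choose a tame section $z:P(E)\to E$. Its coordinates are piecewise monotone, so $\int|z'|\ll1$. Differentiating $P(z(t))=t$ gives $|z'|\ge1/C$. So $P(E)$ has measure $O(1)$. ∎

The next proposition is our main tool. Its first step is a real analogue of the method of counting biased polynomials over finite fields through a few of their derivatives [KLP, SS].

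**Proposition 5.** For $0\le j\le m$, let $\mathcal P_j$ be a space of homogeneous polynomials of degree $j$ on $\mathbb R^\ell$, with $\mathcal P_0=\mathbb R$ and $\partial_i\mathcal P_j\subset\mathcal P_{j-1}$. Put
$$D=\sum_{j=0}^{m-1}(m-j)\dim\mathcal P_j.$$
Let $K\ge1$ and $0<\rho\le K^{-2D}$. Let $f_u(X)$ be a tame function of $u$ in a bounded box and $X$ in a bounded cube of $\mathbb R^\ell$. Assume:

1. Its $X$-derivatives of order at most $m+1$ are continuous and $O(1)$. At every point, its Taylor term of degree $j\le m$ lies in $\mathcal P_j$.
2. For all $u,u',X$ we have $|u-u'|\ll\rho^{-1/2}|\nabla^mf_u(X)-\nabla^mf_{u'}(X)|$.

Then for every $\gg1/K$-separated set $\mathcal U$ of parameters,
$$\sum_{u\in\mathcal U}\operatorname{vol}\{X:|\nabla f_u(X)|\le\rho^m\}\ll K^{2\ell}.$$

*Proof.* Fix a large constant $C$ and then a small constant $c$. Consider polynomials $P=\sum_{j=1}^mP_j$ with $P_j\in\mathcal P_j$ and $|P_j|\le C\rho^{j-m-1}$. Call such a $P$ *$r$-flat* if, for some $\mu\in\mathbb R$ and some $J$ with $|J|=\ell-r$, the set
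$$\pi_J\{Z\in[-1,1]^\ell:\ |\nabla P(Z)|\le C,\ |P(Z)-\mu|\le1\}$$
contains a cube of side $c$.

*Step 1: the $r$-flat polynomials are covered by $O(\rho^{-rD})$ unit balls.* We may fix $J$. After shrinking the cube to a grid cube, we may fix it as well. Choose in it a finite set $\Gamma$ on which polynomials of degree at most $m$ are determined by their values.

Sort the polynomials into classes in which the $r$ derivatives $\partial_iP$, $i\notin J$, agree up to $O(1)$. The number of classes is
$$\ll\prod_{j=1}^m\rho^{(j-m-1)\,r\dim\mathcal P_{j-1}}=\rho^{-rD}.$$
Fix $P^0$ in a class. Any $P$ in that class, with its associated $\mu$, satisfies
$$P-\mu=P^0+G(\pi_JZ)+O(1)$$
coefficientwise, for some polynomial $G$ of degree at most $m$.

For each $\zeta\in\Gamma$ there is $Z\in[-1,1]^\ell$ with $\pi_JZ=\zeta$, $|\nabla P(Z)|\le C$ and $|P(Z)-\mu|\le1$. So $G(\zeta)=-P^0(Z)+O(1)$, and the gradient of $P^0$ along the fibre over $\zeta$ is $O(1)$ at $Z$.

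By Lemma 4 on that fibre, $G(\zeta)$ lies in $O(1)$ unit intervals that depend only on $P^0$ and $\zeta$. Hence $G$, and so $P$, lies in $O(1)$ unit balls.

*Step 2: few parameters give flat polynomials.* Put
$$P_{u,X_0}(Z)=\rho^{-m-1}\sum_{j=1}^m\frac1{j!}\nabla^jf_u(X_0)(\rho Z)^j.$$
Let $U_r$ be the set of all real parameters $u$ for which some $P_{u,X_0}$ is $r$-flat. This set is tame.

Specify $P_{u,X_0}$ up to $O(1)$, and specify a point $X_1$ of a $\rho$-net within $O(\rho)$ of $X_0$. These data determine $\nabla^mf_u(X_1)$ up to $O(\rho)$. By assumption 2, they determine $u$ up to $O(\rho^{1/2})$. Therefore
$$\mathcal N(U_r,\rho^{1/2})\ll\rho^{-\ell-rD}.$$
Since $\rho^{1/2}\le1/K$, Lemma 3(a) gives
$$\#(\mathcal U\cap U_r)\ll K^{2\ell+2rD}.$$

*Step 3: summation.* Suppose that $E_u=\{|\nabla f_u|\le\rho^m\}$ is nonempty. Take $J$ and $X_0$ from Lemma 3(b), and put $r=\ell-|J|$. Then $\operatorname{vol}E_u\ll\rho^r$.

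By Taylor's theorem, $|\nabla P_{u,X_0}(Z)|\le C$ whenever $Z\in[-1,1]^\ell$ and $X_0+\rho Z\in E_u$. So the set where $|\nabla P_{u,X_0}|\le C$ has $J$-projection of volume $\gg1$. By Lemma 4, this remains true after imposing $|P_{u,X_0}-\mu|\le1$ for a suitable $\mu$. Lemma 3(c) now shows that $u\in U_r$.

The sum in the proposition is therefore $\ll\sum_{r=0}^\ell K^{2\ell+2rD}\rho^r\ll K^{2\ell}$. ∎

## 6. High moments

**Proposition 6.** There is an absolute constant $c>0$ such that the following holds for all sufficiently large $n$, with $T=\exp(cn^{1/3}\log n)$. Let $S$ be a primitive sum of length $K$, with $\lambda=K^\tau$ and $(n-1)/2\le\tau\le T$. Then for some integer $k\in[\tau,2\tau]$,
$$\|S\|_{2k}^{2k}\ll K^{k(n+1)-\tau+\varepsilon}.$$

**Proof of Theorem 1(c), assuming Proposition 6.** Let $n$ be large, and consider a term of (3.1). If $K\ge\lambda^{2/(n-1)}$, then Proposition 2(ii) and (3.2) give $\|S^*\|_1\ll K^{(n+1)/2}R^\varepsilon$.

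Otherwise $\lambda\le R^2$, and we use (3.3). If $K/g\ge\lambda^{1/T}$, then Proposition 6 and (3.2) give $\|S_g^*\|_1\ll(K/g)^{(n+1)/2}R^\varepsilon$. If $K/g<\lambda^{1/T}$, then trivially
$$S_g^*\ll(K/g)^n\le(K/g)^{(n+1)/2}R^{n/T}.$$
Summing over $g$ and $K$ gives $\theta_n\le n/T$. After decreasing $c$, this proves (c) for large $n$. Part (a) covers the remaining $n$, after decreasing $c$ again. ∎

The rest of the paper proves Proposition 6. We may assume that $K$ is large. Put $n'=\lfloor n/4\rfloor$.

In §§7 and 8 we choose $k$ and a nonzero polynomial $F$ on $(\mathbb R^{n'})^k$, whose nonvanishing expresses general position. For each $n$ only finitely many pairs $(k,F)$ occur, so constants may depend on them. We first reduce to configurations with $F\ne0$, using a broad–narrow argument in the style of Bourgain and Guth [BG].

**Lemma 7.** There are an integer $B$ and a constant $c_0>0$ with the following property. Choose one point in each of at least $\frac12B^{n/3-1}$ distinct closed grid cubes of side $1/B$ in $[0,1]^{n-1}$. Then there are a set $J$ of $n'$ coordinates and points $p_1,\dots,p_k$ among those chosen such that
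$$|F(\pi_Jp_1,\dots,\pi_Jp_k)|\ge c_0.$$

*Proof.* By compactness it is enough to find a nonzero value.

If $F$ vanishes on $Y^k$, then $Y$ lies in the zero set of a nonzero polynomial of degree at most $\deg F$. To see this, substitute points of $Y$ one argument at a time, keeping the polynomial nonzero for as long as possible.

So if all the values vanished, our points would lie in a tame set whose projections to $n'$ or more coordinates are all null. By (5.1), that set meets $O(B^{n'-1})$ grid cubes, with a constant independent of $B$. This is impossible for large $B$. ∎

Let $B'$ be a sufficiently large power of $B$, chosen after $c_0$. The points $(y,\xi)\in\mathbb R^n$ attached to our vectors are $\gg1/K$-separated. For a half-open $B$-adic cube $\square$ in these coordinates, let $S_\square$ be the corresponding part of $S$.

For a given $Q$, choose $\square$ of side $s\in[1/K,1]$ to maximize $s^{-n/3}|S_\square|$. Then $|S|\ll s^{-n/3}|S_\square|$. If $s<B/K$, this gives $|S|\ll K^{n/3}$.

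Otherwise each of the $B^n$ children of $\square$ has a sum of size at most $B^{-n/3}|S_\square|$. So at least $\frac12B^{n/3}$ children have a sum of size at least $\frac12B^{-n}|S_\square|$. At least $\frac12B^{n/3-1}$ of these have distinct $\xi$-projections. In each of them choose a subcube of side $s/B'$ whose sum has size $\gg|S_\square|$.

Rescale $\square$ to the unit cube and apply Lemma 7 to the $\xi$-centres of these subcubes. We obtain
$$|S|^{2k}\ll K^{2kn/3}+\sum_\square s^{-2kn/3}\sum_{(\square_1,\dots,\square_k)}\prod_{i=1}^k|S_{\square_i}|^2.\tag{6.1}$$
The inner sum has $O(1)$ terms. In each term the $\square_i\subset\square$ have side $s/B'$. After a permutation of the $\xi$-coordinates, their rescaled $\xi$-centres $(p_1,\dots,p_k)$ lie in the compact set
$$\mathcal C=\{(p_i)\in([0,1]^{n-1})^k:\ |F(\pi p_1,\dots,\pi p_k)|\ge c_0\},$$
where $\pi$ is the projection to the first $n'$ coordinates. The set $\mathcal C$ does not depend on $B'$.

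Fix one such term. Put $H=sK\ge1$, so that $\square$ contains $O(H^n)$ vectors. For tuples $\mathbf v,\mathbf w$ of vectors occurring in $S$, with $v_i,w_i$ in $\square_i$, define
$$f(Q)=\frac1K\sum_{i=1}^k\big(|v_i|_Q-|w_i|_Q\big),\qquad E_{\mathbf v,\mathbf w}=\{Q\in\Omega:|\nabla f(Q)|\le\delta\},\qquad\delta=K^{1-\tau/2}.$$

Expand the product in (6.1) and integrate against a smooth cutoff. Each integral of $e(\lambda f)$ is $O(\operatorname{vol}E_{\mathbf v,\mathbf w})+O_A(K^{-A})$. To see this, take a partition of unity at scale $\lambda^{-1/2}$. On a piece containing a point where $|\nabla f|>\delta$, the rescaled phase has gradient $\gg K$ and bounded higher derivatives, so we can integrate by parts.

It now suffices to prove, when $\Omega$ is a coordinate cube, that
$$\sum_{\mathbf v,\mathbf w}\operatorname{vol}E_{\mathbf v,\mathbf w}\ll H^{kn}K^{k-\tau+\varepsilon}.\tag{6.2}$$
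Indeed, there are $O(s^{-n})$ cubes of side $s$, and $s^{-n-2kn/3}H^{kn}\le K^{kn}$ because $k\ge3$.

We prove (6.2) in two ranges, separated at $\tau=C_*n$, where $C_*=4\cdot10^6$. From now on $\xi^0$ denotes the $\xi$-corner of $\square$.

## 7. The range $(n-1)/2\le\tau\le C_*n$

Take $k=\lceil\tau\rceil$ and $a_0=\lfloor n'/2\rfloor\ge n/9$. Let $x_i$ and $z_i$ be the vectors $(1,(\xi-\xi^0)/s)\in\mathbb R^n$ attached to $v_i$ and $w_i$. Give $p_i$ a leading coordinate $1$ as well. Then $x_i,z_i=p_i+O(1/B')$. Products of vectors are taken in $\operatorname{Sym}^2\mathbb R^n$, and quotients are identified with orthogonal complements.

Choose $F$ so that the following holds on $\mathcal C$.

> For every $I\subset\{1,\dots,k\}$ with $|I|\le a_0$, the $p_i$ with $i\in I$ are independent. The squares of the images of the other $p_j$ in $\mathbb R^n/\langle p_i:i\in I\rangle$ are also independent.

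It is enough that this holds for the projections to the first $n'+1$ coordinates. There it holds generically, because $k\le\binom{n'+2-a_0}2$ for large $n$.

**Lemma 8.** Let $|I|\le a_0$, and let $U_i\subset\{0\}\times\mathbb R^{n-1}$ be subspaces. Then $\sum_{i\in I}p_iU_i$ has dimension at least $\frac12\sum_{i\in I}\dim U_i$ modulo $\langle p_1^2,\dots,p_k^2\rangle$.

*Proof.* By general position, $\langle p_1^2,\dots,p_k^2\rangle$ meets $\sum_{i\in I}p_i\mathbb R^n$ exactly in $\langle p_i^2:i\in I\rangle$. Extend $(p_i)_{i\in I}$ to a basis and work modulo these squares.

Since $p_i\notin U_i$, the space $p_iU_i$ has $\dim U_i$ distinct leading monomials, all divisible by $p_i$. A quadratic monomial is divisible by at most two of the $p_i$. ∎

Attach two integers to $(\mathbf v,\mathbf w)$:

- $a$ is the number of $i$ with $v_i\ne w_i$.
- $t$ is the number of singular values $\ge K^{-3}$ of the family $(x_i^2)_{i\le k}$ modulo $\langle z_1^2,\dots,z_k^2\rangle$.

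For large $B'$, the $z_j^2$ are uniformly independent.

*Step 1. We have*
$$\operatorname{vol}E_{\mathbf v,\mathbf w}\ll K^{-(\tau-22)t}.\tag{7.1}$$

Let $A$ be the linear map on $\operatorname{Sym}^2\mathbb R^n$ that undoes the rescaling. Then $\|A^{-1}\|\ll K^2$, and
$$\nabla f=A\sum_i(\alpha_ix_i^2-\beta_iz_i^2),\qquad\nabla^2f=A\,M^TYM\,A^T.\tag{7.2}$$
Here $\alpha_i,\beta_i\asymp1$, the matrix $M$ has the $2k$ rows $x_i^2,z_i^2$, and $Y$ is diagonal with entries of absolute value $\asymp1$.

The matrix $M$ has $k+t$ singular values $\gg K^{-3}$. Let $V$ be the corresponding right singular space. The $X\in V$ with $YMX\in MV$ form a subspace of dimension at least $(k+t)-(k-t)=2t$. On this subspace, $|M^TYMX|\gg K^{-6}|X|$.

So at every point $\nabla^2f$ has $2t$ singular values $\gg K^{-10}$, and hence a $2t\times2t$ minor of size $\gg K^{-20t}$. For each minor, fix the variables outside its columns. Apply the area formula to the $2t$ partial derivatives that index its rows. This map is tame, so each value has $O(1)$ nondegenerate preimages. We get $\operatorname{vol}E_{\mathbf v,\mathbf w}\ll\delta^{2t}K^{20t}$, which is (7.1).

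*Step 2. We have*
$$t\ge\tfrac12\min(a,a_0).\tag{7.3}$$

Take a set $I$ of $\min(a,a_0)$ indices with $v_i\ne w_i$. By primitivity, $x_i-z_i=\kappa_iu_i$, where $\kappa_i\gg K^{-2}$ and $u_i$ is a unit vector in $\{0\}\times\mathbb R^{n-1}$. Thus $x_i^2-z_i^2=\kappa_i(x_i+z_i)u_i$.

By Lemma 8 and compactness, the family $(2p_iu_i)_{i\in I}$ modulo $\langle p_j^2\rangle$ has at least $|I|/2$ singular values $\gg1$. For large $B'$, the same holds for $((x_i+z_i)u_i)_{i\in I}$ modulo $\langle z_j^2\rangle$. Since $K$ is large, (7.3) follows.

*Step 3. The number of pairs $(\mathbf v,\mathbf w)$ with a given $t$ is*
$$\ll H^{kn}K^{tn+C_2n},\tag{7.4}$$
*where $C_2$ is an absolute constant.*

Modulo $\langle z_j^2\rangle$, all the $x_i^2$ lie within $K^{-3}$ of a $t$-dimensional space. Choose $t$ of them whose projections to that space span maximal volume. Together with the $z_j^2$, they span a space $E$ of dimension at most $2k$. By Cramer's rule,
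$$\operatorname{dist}(x_i^2,E)\ll K^{-3}\qquad\text{for all }i.$$
Fix $\mathbf w$, the $t$ chosen vectors, and the first coordinates of all the $v_i$. There are $O(H^{kn}K^{tn+k})$ choices, and $E$ is now fixed.

Consider the linear map
$$T_E:(u_i)\mapsto(2p_iu_i\bmod E)\qquad\text{on }(\{0\}\times\mathbb R^{n-1})^k.$$
Apply Lemma 8 to groups of at most $a_0$ indices. The kernel of $T_E$ has dimension at most $4k\lceil k/a_0\rceil\le C_1n$, with $C_1$ absolute. By compactness of $\mathcal C$ and of the Grassmannians, all but at most $C_1n$ singular values of $T_E$ are $\gg1$.

The difference $u$ of two distinct remaining solutions $(x_i)$ satisfies $|u|\gg1/K$ and
$$|T_Eu|\ll|u|/B'+K^{-3}.$$
For large $B'$ and $K$, the projection of $u$ to the span of the exceptional singular vectors therefore has length at least $|u|/2$. So the solutions project to a $\gg1/K$-separated set in a bounded region of dimension at most $C_1n$. This proves (7.4).

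*Step 4. The number of pairs with a given $a\ge1$ and $E_{\mathbf v,\mathbf w}\ne\emptyset$ is*
$$\ll H^{kn}K^{6a+n(a-n-1)_++\varepsilon}.\tag{7.5}$$

The indices with $v_i=w_i$ cancel in (7.2), and they contribute $O(H^{n(k-a)})$ choices. For the other indices, fix the first coordinates of $v_i,w_i$, and fix $\alpha_i,\beta_i$ to within $K^{-2}$. There are $O(K^{6a})$ choices.

Each $x_i$ and $z_i$ now ranges over a $\gg1/H$-separated set. Since $K^2\delta\le K^{-2}\le H^{-2}$, we have
$$\Big|\sum_i(\alpha_ix_i^2-\beta_iz_i^2)\Big|\ll H^{-2}.$$
Majorize this condition by a Fejér kernel. The number of solutions is bounded by an average of a product of $2a$ sums of the type in (2.1). Apply Hölder's inequality and (2.1) to $2\min(a,n+1)$ of the factors, and bound the others trivially. This gives $O(H^{(n-1)(a+(a-n-1)_+)+\varepsilon})$ solutions, and (7.5) follows.

*Step 5. Conclusion.* Pairs with $a=0$ contribute $O(H^{kn})$ to (6.2). Every other class $(a,t)$ contributes $O(H^{kn}K^{e+\varepsilon})$, where $e$ is bounded as follows.

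- If $1\le a\le a_0$, then (7.1), (7.3) and (7.5) give $e\le6a-(\tau-22)a/2$.
- If $a>a_0$ and $\tau\le1.01n$, then $t\ge n/18$. The same estimates give
$$e\le7n+0.01n^2-(n/2-23)\,n/18.$$
- If $a>a_0$ and $\tau>1.01n$, then (7.1), (7.3) and (7.4) give
$$e\le C_2n-(0.01n-22)\,n/18.$$

For large $n$ all three bounds are negative. Since $k\ge\tau$, this proves (6.2) in the present range.

## 8. The range $C_*n\le\tau\le T$

We apply Proposition 5 on slices parallel to a subspace $\mathcal L$ of quadratic forms. The $m$-th derivatives along $\mathcal L$ must determine $k$ frequencies, while the lower derivatives must span a much smaller space.

**Choice of parameters.** We claim that there are integers $m\ge2$ and $h$ such that
$$100(nm^3)^{1/2}\le h\le n',\qquad48mM\le\tau\le\frac{Mh^2}{100nm^2},\qquad M:=\binom{h+2m-2}{2m-2}.\tag{8.1}$$

Let $2\le m\le m_0=\lfloor c_1n^{1/3}\rfloor$, where $c_1$ is a small absolute constant. Put $h_m=\lceil100(nm^3)^{1/2}\rceil$. For $h_m\le h\le n'$, the endpoints of the interval for $\tau$ in (8.1) have ratio greater than $2$. Increasing $h$ by one multiplies $M$ by at most $2$.

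So for fixed $m$ these intervals cover an interval $[A_m,A_m']$. For large $n$ we have $A_2\le C_*n$, and
$$A_{m+1}\le48(m+1)\frac{(2h_{m+1})^{2m}}{(2m)!},\qquad A_m'\ge\frac{(n')^{2m}}{100n\,(2m)!}.$$
Hence, with $C$ absolute,
$$A_{m+1}/A_m'\le4800(m+1)\,n\,(Cm^3/n)^m.$$
This is $O(n^{-3/10})$ for $2\le m\le n^{1/10}$. It is $O(n^22^{-m})$ for $n^{1/10}<m\le m_0$, provided $Cc_1^3\le1/2$. Both implied constants are absolute, so for large $n$ consecutive intervals leave no gap. Finally, $A_{m_0}'\ge\exp(cn^{1/3}\log n)$ for a small absolute $c$. This proves the claim and fixes $T$.

Put
$$k=\lfloor2\tau\rfloor,\qquad b=\Big\lfloor\frac{h^2}{16nm^2}\Big\rfloor\ge\frac{h^2}{25nm^2}.$$
From (8.1) we obtain
$$k\le\frac{bM}2,\qquad k(h+1)\le\binom{h+2m}{2m},\qquad4mb\le h,\qquad n(b+1)\Big(\frac{2m}h\Big)^2\le\frac12.\tag{8.2}$$

**The subspace.** Identify a quadratic form $X$ with the polynomial $X(1,\xi)$. Let $\mathcal L$ be the span of the monomials
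$$1,\qquad\xi_j\ \ (\text{all }j),\qquad\xi_i\xi_j\ \ (i,j\le h),\qquad\xi_i\xi_j\ \ (i\le b,\ \text{all }j).$$
Let $\ell=\dim\mathcal L$, and let $\mathcal L^j$ be the span of the products of $j$ elements of $\mathcal L$. These spaces are invariant under translations and dilations of $\xi$.

Let $\mathcal P_j$ be the span of the functions $X\mapsto X(1,\xi)^j$ on $\mathcal L$, as $\xi$ varies. Then $\dim\mathcal P_j=\dim\mathcal L^j$, since both equal the rank of the kernel $X(1,\xi)^j$. Differentiation maps $\mathcal P_j$ into $\mathcal P_{j-1}$.

At most $n(b+1)$ monomials of $\mathcal L$ involve a variable beyond $\xi_h$. For $1\le i\le m$ we have
$$\binom{h+2i-2}h\le\Big(\frac{2m}h\Big)^2\binom{h+2i}h.$$
So by (8.2), for $j\le m-1$,
$$\dim\mathcal L^j\le\sum_{i=0}^j\big(n(b+1)\big)^i\binom{h+2j-2i}h\le2\binom{h+2j}h\le2^{j-m+2}M.$$
In the notation of Proposition 5, this gives
$$\ell\le2M,\qquad D\le8M.\tag{8.3}$$

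**General position.** We choose $F$ so that, on $\mathcal C$, elements of $\mathcal L^m$ take arbitrary prescribed values and gradients at $p_1,\dots,p_k\in\mathbb R^{n-1}$. We check that a generic condition on the first $h$ coordinates is enough.

Let $\mathcal G$ be the space of polynomials of degree at most $2m-1$ in $\xi_1,\dots,\xi_h$ that lie in the ideal $(\xi_1,\dots,\xi_b)$. Then
$$\dim\mathcal G=\sum_{i=h-b+1}^h\binom{i+2m-2}{2m-2}\ge bM\Big(1-\frac bh\Big)^{2m-2}\ge\frac{bM}2\ge k.$$
So elements of $\mathcal G$ take arbitrary values at $k$ generic points.

Since $\xi_j\mathcal G\subset\mathcal L^m$, a polynomial $\sum_{j>h}\xi_jg_j$ with $g_j\in\mathcal G$ realizes any prescribed derivatives in the directions $j>h$. By (C) and (8.2), we can then correct the values and the first $h$ derivatives by adding a polynomial of degree at most $2m$ in $\xi_1,\dots,\xi_h$. That polynomial also lies in $\mathcal L^m$.

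Let $\Psi$ be the vector of monomials in $\mathcal L^m$. We have shown that the $kn$ vectors $\Psi(p_i),\partial_j\Psi(p_i)$ are independent. By compactness they are uniformly independent on $\mathcal C$. So if $B'$ is large, $x_i,x_i'=p_i+O(1/B')$ and $Y_i,Y_i'\asymp1$, then
$$\Big|\sum_iY_i\Psi(x_i)-\sum_iY_i'\Psi(x_i')\Big|\gg\sum_i\big(|Y_i-Y_i'|+|x_i-x_i'|\big).\tag{8.4}$$

**Application of Proposition 5.** Fix $\mathbf w$ and a slice $\Omega\cap(Q_0+\mathcal L)$. This slice is a cube, because $\mathcal L$ is a coordinate subspace. Let $u=(y^{(i)},\xi^{(i)})_{i\le k}$ range over the real points of $\prod_i\square_i$ with all $y^{(i)}\in[1/4,2]$. On the slice,
$$f_u(Q)=\sum_iy^{(i)}Q(1,\xi^{(i)})^{1/2}-\frac1K\sum_i|w_i|_Q.$$
This family is tame and satisfies assumption 1. The tuples $\mathbf v$ give a $\gg1/K$-separated set of parameters.

Take $\rho=K^{-\tau/(3m)}$. By (8.1) and (8.3),
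$$\rho\le K^{-16M}\le K^{-2D},\qquad\delta\le\rho^m.$$

To check assumption 2, put $Y_i=y^{(i)}Q(1,\xi^{(i)})^{1/2-m}\asymp1$. Apart from a term independent of $u$, the derivative $\partial_{X_1}\cdots\partial_{X_m}f_u$ is a nonzero constant times
$$\sum_iY_i\,X_1(1,\xi^{(i)})\cdots X_m(1,\xi^{(i)}).$$
So $|\nabla^mf_u-\nabla^mf_{u'}|$ controls the difference of the corresponding vectors $\sum_iY_i\Psi(\xi^{(i)})$.

Passing from $\xi^{(i)}$ to $x_i=(\xi^{(i)}-\xi^0)/s$ acts on $\Psi$ by a linear map of norm $O(s^{-2m})=O(K^{2m})$. Also, $u$ is a Lipschitz function of $(Y_i,x_i)_i$. Therefore (8.4) gives
$$|u-u'|\ll K^{2m}|\nabla^mf_u-\nabla^mf_{u'}|.$$
Since $K^{2m}\le K^{8M}\le\rho^{-1/2}$, assumption 2 holds.

Apply Proposition 5, integrate over the slices, and sum over $\mathbf w$. We get
$$\sum_{\mathbf v,\mathbf w}\operatorname{vol}E_{\mathbf v,\mathbf w}\ll H^{kn}K^{2\ell}.$$
Finally, $2\ell\le4M\le\tau/24\le k-\tau$. This proves (6.2), and completes the proofs of Proposition 6 and Theorem 1. ∎
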